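\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsfonts,amsthm}
\usepackage{hyperref}

\title[Chow varieties and odd symplectic Berezinians]{Chow varieties and odd symplectic Berezinians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem*{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]

\def\co{\colon\thinspace}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Sh}{Sh}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
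\newcommand{\cP}{\mathcal P}
\newcommand{\red}{\mathrm{red}}
\newcommand{\pair}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
The virtual canonical bundle of the moduli stack of sheaves on a
Calabi--Yau threefold is the Berezinian of a family of odd symplectic
superspaces. We prove that for sheaves of dimension at most one it is
trivial over a neighbourhood of each point of the Chow variety. This
is the conjecture of Maulik and Toda on which their definition of
Gopakumar--Vafa invariants depends. We obtain it in Toda's stronger
form, with no stability condition, and on the non-reduced stack. We
then show that the Berezinian is a square already on the Chow variety,
compatibly with addition of cycles. Hence there is one global
orientation which is of Calabi--Yau type at every cycle. The even
counterpart of these results is that the moduli spaces used for
counting curves on a projective Calabi--Yau fourfold are always
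orientable.
\end{abstract}

\maketitle

The counting of sheaves on a Calabi--Yau threefold $X$ rests on odd
symplectic geometry. For a coherent sheaf $E$, Serre duality makes
$\Ext^*(E,E)$ an odd symplectic superspace. The Berezinians of these
superspaces form a line bundle $K$ on the moduli stack, the
\textit{virtual canonical bundle}. A square root of $K$, that is, a
bundle of half-densities, is called an \textit{orientation}. It is the
datum needed for gluing the perverse sheaf of vanishing
cycles~\cite{bbdjs}.

Maulik and Toda~\cite{mt}, following earlier
proposals~\cite{hst,kl}, used this perverse sheaf to define the
Gopakumar--Vafa invariants of $X$. They push it forward along the map
$\pi$ which sends a one-dimensional sheaf to its cycle, a point of the
Chow variety. The outcome depends on the orientation. For example, on
the Jacobian of a rigid curve a wrong choice replaces the constant
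sheaf by a local system with no cohomology. Maulik and Toda therefore
admit only \textit{Calabi--Yau orientations}, those which are trivial
on the preimage of a neighbourhood of the cycle in question. These
exist only if $K$ itself is trivial there. They conjectured that it
always is, showed that $K$ is numerically trivial on the fibres of
$\pi$, and verified the conjecture in examples such as local surfaces.
Toda~\cite{toda} extended the conjecture from stable sheaves to the
whole moduli stack, and under this hypothesis proved independence of
the stability condition and invariance under flops. We know of no
earlier proof of either version.

A related fact is an identity of Khudaverdian and
Voronov~\cite{kv}: the Berezinian of an odd symplectic space is the
square of the Berezinian of a Lagrangian half. In a family such as
$\Ext^*(E,E)$ there need be no Lagrangian half. However, once the two
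arguments are separated, $\Ext^*(E,F)$ and $\Ext^*(F,E)$ are Lagrangian
halves of their sum. Thus $K$ is the restriction to the diagonal of a
symmetric line bundle $\pair{E}{F}$, and one can try to split this line
bundle into two halves exchanged by the symmetry.

We show that all this can be done on the Chow variety. First we prove
that $\pair{E}{F}$ is trivial over a neighbourhood of any pair of
cycles (Theorem~\ref{thm:local}). This settles both versions of the
conjecture, and implies that $\pair{E}{F}$ comes from a line bundle $P$
on pairs of cycles (Theorem~\ref{thm:descent}). Then we split $P$ and
obtain a line bundle $q$ on the Chow variety such that
\begin{equation}\label{eq:main}
    K\cong(\pi^*q)^{\otimes 2},\qquad
    q(\gamma+\delta)\cong q(\gamma)\otimes q(\delta)\otimes P(\gamma,\delta)
\end{equation}
(Theorem~\ref{thm:square}). This is more than the conjecture asks for.
It gives a single orientation of the whole stack which is Calabi--Yau at
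all cycles and is compatible with direct sums. In~\cite{kv} the odd
identity is set beside Liouville's theorem for an even form. The same
parallel appears here in an orientability theorem for Calabi--Yau
fourfolds (Theorem~\ref{thm:four}).

Several ingredients are known. The moving argument below is Chow's
method of projections~\cite{roberts}, applied to families of sheaves.
The description of Chow forms by determinants is due to Knudsen and
Mumford~\cite{km}. Incidence divisors on spaces of cycles were
constructed by Barlet and Kaddar~\cite{bk} and by Ross~\cite{ross}. Ross
descends a determinant line bundle from Hilbert schemes to seminormal
Chow varieties, which is the closest precedent for
Theorem~\ref{thm:descent}. The idea of extracting a square root of $K$
from the symmetry of $\pair{E}{F}$ belongs to Nekrasov and
Okounkov~\cite{no}. Orientations compatible with direct sums, as
required by Kontsevich and Soibelman~\cite{ks}, were constructed by
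Joyce and Upmeier~\cite{ju}. These existence theorems do not address the
Calabi--Yau condition.

\section{Recollection of the virtual canonical bundle}\label{sec:recall}

Here we fix notation and state the conjecture. All schemes and stacks
are locally of finite type over $\CC$. Throughout, $X\subset\PP^N$ is a
smooth connected projective variety of dimension $n$. It is called
\textit{Calabi--Yau} if its canonical bundle is trivial.

For a perfect complex $V$ on a scheme or an algebraic stack $S$, let
$\Ber V$ be its determinant line bundle~\cite{km,deligne}. Its fibre at
a point is the Berezinian of the cohomology of the fibre of $V$,
regarded as a superspace. It commutes with base change and is
canonically trivial where $V$ is acyclic. It defines a homomorphism
$K_0(S)\to\Pic S$ on the Grothendieck ring of perfect complexes, and
\begin{equation}\label{eq:product}
    \Ber(V\otimes W)\cong(\Ber V)^{\rk W}\otimes(\Ber W)^{\rk V}.
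\end{equation}
Here the rank is the Euler characteristic of a fibre, a locally
constant function on $S$.

A \textit{family} of sheaves is an $S$-flat coherent sheaf on
$X\times S$. It is a perfect complex, because $X$ is smooth. Write
$R\Gamma_S$ for the derived direct image to $S$, and $\RHom_S(E,F)$ for
$R\Gamma_S(E^\vee\otimes F)$, all operations being derived. We set
\begin{equation*}
    \pair{E}{F}:=\Ber\RHom_S(E,F).
\end{equation*}
The class of this line bundle is additive in each of
$[E],[F]\in K_0(X\times S)$. The virtual canonical bundle is
$K=\pair{E}{E}$, for the universal family $E$.

Recall the linear algebra of~\cite[\S3]{kv}. Let $V=V_0\oplus V_1$ be a
decomposition of a symplectic superspace into Lagrangian subspaces. An
even form identifies $V_1$ with $V_0^*$, so $\Ber V$ is trivial. An odd
form identifies $V_1$ with $V_0^*$ with the parity reversed, so
$\Ber V_1=\Ber V_0$ and $\Ber V=(\Ber V_0)^{2}$. On a Calabi--Yau
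variety this applies to $V_0=\RHom_S(E,F)$ and $V_1=\RHom_S(F,E)$, since
$V_1\cong V_0^\vee[-n]$. Hence
\begin{equation}\label{eq:sym}
    \pair{F}{E}\cong\pair{E}{F}\quad(n\text{ odd}),\qquad
    \pair{F}{E}\cong\pair{E}{F}^{-1}\quad(n\text{ even}).
\end{equation}
In particular, for $n=3$,
\begin{equation}\label{eq:sum}
    K(E\oplus F)\cong K(E)\otimes K(F)\otimes\pair{E}{F}^{2}.
\end{equation}

A \textit{square root} of a line bundle $L$ is a line bundle together
with an isomorphism of its square with $L$. Square roots form a gerbe
with band $\ZZ/2$, and \'etale cohomology with these coefficients agrees
with singular cohomology. Therefore on a scheme of finite type,
reduced or not, the algebraic and the topological square roots of $L$
form equivalent groupoids. To give a square root on a moduli stack it is
thus enough to give a topological square root for each family,
compatibly with base change.

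Let $\cM_a$ be the stack of all coherent sheaves on $X$ with support of
dimension at most $a$. Let $C_a$ be the Chow variety of effective
$a$-cycles of all degrees, including the zero cycle; see~\cite{kollar}.
Its connected components are reduced projective schemes. Addition of
cycles is a morphism. If $|\gamma|$ denotes the support of $\gamma$, the
condition $x\in|\gamma|$ is closed in $X\times C_a$. The Chow form
defines a morphism
\begin{equation*}
    \pi\co\cM_a^{\red}\to C_a,
\end{equation*}
sending a sheaf to the sum of the $a$-dimensional components of its
support, taken with multiplicities. Note that
\begin{equation}\label{eq:lower}
    \dim\bigl(\supp E\setminus|\pi(E)|\bigr)<a.
\end{equation}
An open set $U$ in a Chow variety, or in a product of such, determines
an open substack of the corresponding (non-reduced) stack. We indicate
it by the subscript $U$, and say that a line bundle is \textit{trivial
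over $U$} if it is trivial on this substack.

\begin{conj}[{\cite[\S2]{mt}, \cite[\S2]{toda}}]
Let $X$ be a Calabi--Yau threefold. Every $\gamma\in C_1$ has an open
neighbourhood $U$ such that $K$ is trivial on $(\cM_1^{\red})_U$.
\end{conj}

This is the form given in~\cite{toda}. In~\cite{mt} only stable sheaves
with Euler characteristic one are considered.

\section{Berezinian near a given pair of cycles}

The Calabi--Yau condition plays no role in this section, and the
dimension of $X$ is arbitrary.

\begin{thm}\label{thm:local}
Let $E$ and $F$ be the two universal families on $\cM_a\times\cM_b$.
\begin{enumerate}
\item If $a+b\le n-2$, then $\pair{E}{F}$ is trivial.
\item If $a+b=n-1$, then every point of $C_a\times C_b$ has a Zariski
open neighbourhood over which $\pair{E}{F}$ is trivial.
\end{enumerate}
\end{thm}

The plan is to replace $F$ by a family disjoint from $E$, at the cost of
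terms pulled back from $\PP^n$, and to compute those terms directly.
There is one complication. The small components of the supports,
those in~\eqref{eq:lower}, are not seen by the Chow variety and may lie
anywhere in $X$. We deal with them by letting all auxiliary choices vary
and using the following form of Hartogs' theorem.

\begin{lm}\label{lm:hartogs}
Let $T$ be a smooth irreducible variety, $V$ a perfect complex on
$S\times T$, and $\Omega\subset S\times T$ an open subset. Suppose that
for each $\CC$-point $s$ of $S$, the set of $t$ such that
$(s,t)\in\Omega$ and the fibre of $V$ at $(s,t)$ is not acyclic has
codimension at least two in $T$. Then $\Ber V$ is trivial on $\Omega$.
\end{lm}

\begin{proof}
Let $Z\subset\Omega$ be the support of $V$, a closed subset. On
$\Omega\setminus Z$ the bundle $\Ber V$ has a canonical trivialization.
We claim that it extends uniquely to $\Omega$. By uniqueness, this may
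be checked on an atlas, so let $S$ be a scheme of finite type.

The bound on codimension holds over all points of $S$, by the
constructibility of fibre dimension. The map $\Omega\to S$ is flat with
regular fibres. Hence for $z\in Z$ the depth of $\cO_{\Omega,z}$ is at
least the dimension of the local ring of the fibre at $z$, which is at
least two. It follows that sections of line bundles extend uniquely
across $Z$. Apply this to the trivializing section and to its inverse.
\end{proof}

Now we compute the terms coming from projective space.

\begin{lm}\label{lm:proj}
Let $p\co X\to\PP^n$ be a finite morphism. Let $E$ be a family of sheaves
of dimension at most $a$ on $X$, and $B$ a family of sheaves of
dimension at most $b$ on $\PP^n$, both over $S$. Then $\pair{E}{p^*B}$
is trivial in each of the following cases.
\begin{enumerate}
\item $a+b\le n-2$.
\item $a+b=n-1$, and there are closed subsets $Z,Z'\subset\PP^n\times S$
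and linear subspaces $\Lambda,\Lambda'\subset\PP^n$ of codimensions
$a+1$ and $b+1$ such that for all $\CC$-points $s$
\begin{align*}
    \dim\bigl(p(\supp E_s)\setminus Z_s\bigr)&<a, & \Lambda\cap Z_s&=\varnothing,\\
    \dim\bigl(\supp B_s\setminus Z'_s\bigr)&<b, & \Lambda'\cap Z'_s&=\varnothing.
\end{align*}
\end{enumerate}
\end{lm}

\begin{proof}
Let $h^i\in K_0(\PP^n)$ be the class of the structure sheaf of a linear
subspace of codimension $i$, so that $h^{n+1}=0$. Since $\chi(h^i)=1$
for $0\le i\le n$, the basis dual to $h^i$ under the pairing $\chi(xy)$
is $h^{n-i}-h^{n-i+1}$. Hence the class of the diagonal in
$K_0(\PP^n\times\PP^n)$ is $\sum h^i\boxtimes(h^{n-i}-h^{n-i+1})$.
Applying this kernel to $B$, we find in $K_0(S)$
\begin{equation}\label{eq:beil}
    \bigl[\RHom_S(E,p^*B)\bigr]=\sum_{i=0}^n\alpha_i\,(\beta_{n-i}-\beta_{n-i+1}),
\end{equation}
where $\alpha_i=\RHom_S(E,p^*h^i)$ and
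$\beta_j=R\Gamma_S(B\otimes h^j)$.

These classes can be computed with any linear subspace of the right
codimension. The subspaces of codimension $i$ meeting a given set of
dimension $e$ form a subset of codimension at least $i-e$ in the
Grassmannian. Consequently $\rk\alpha_i=0$ for $i\ge a+1$. For
$i\ge a+2$, Lemma~\ref{lm:hartogs}, with $T$ the Grassmannian and
$\Omega=S\times T$, shows that $\Ber\alpha_i$ is trivial. In the same way
$\rk\beta_j=0$ for $j\ge b+1$, and $\Ber\beta_j$ is trivial for
$j\ge b+2$.

Now apply~\eqref{eq:product} to~\eqref{eq:beil}. In case (1) every term
has trivial Berezinian. In case (2) only $i=a$ and $i=a+1$ contribute,
and
\begin{equation}\label{eq:halves}
    \pair{E}{p^*B}\cong(\Ber\alpha_{a+1})^{\rk\beta_b}\otimes
    (\Ber\beta_{b+1})^{\rk\alpha_a}.
\end{equation}
For $\alpha_{a+1}$ use Lemma~\ref{lm:hartogs} once more, taking for
$\Omega$ the set of pairs $(s,t)$ such that the subspace $t$ misses
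$Z_s$. On $\Omega$, acyclicity can fail only if $t$ meets
$p(\supp E_s)\setminus Z_s$, a condition of codimension at least two. As
$\Omega$ contains $S\times\{\Lambda\}$, the bundle $\Ber\alpha_{a+1}$ is
trivial. The same argument with $Z'$ and $\Lambda'$ applies to
$\Ber\beta_{b+1}$.
\end{proof}

Next we describe how to move a family. Let $\cP$ be the space of linear
maps $\CC^{N+1}\to\CC^{n+1}$ which vanish at no point of $X$. It is a
non-empty open subset of a vector space. Each element defines a finite
morphism $p\co X\to\PP^n$. The universal morphism
$X\times\cP\to\PP^n\times\cP$ is finite, and it is flat because both
sides are smooth of the same dimension.

Define a relation on $X$:
\begin{equation*}
    R_p:=\{(x,y)\mid x\ne y,\ p(x)=p(y)\}\cup
         \{(x,x)\mid p\text{ is ramified at }x\}.
\end{equation*}
It is the support of the ideal of the diagonal in $X\times_{\PP^n}X$.
The same description for the universal morphism shows that the condition
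$(x,y)\in R_p$ is closed in $X\times X\times\cP$. The relation has finite
fibres, so the image $R_p(A)$ of a closed set $A$ is closed, of dimension
at most $\dim A$.

For a family $F$ define the \textit{residual family} $\Psi_pF$ by the
exact sequence
\begin{equation}\label{eq:residual}
    0\to\Psi_pF\to p^*p_*F\to F\to0.
\end{equation}
Here $p$ may depend on the point of the base. The last map is onto
because $p$ is finite. The two sheaves on the right are flat over the
base and commute with base change, so the same is true of $\Psi_pF$. For
a single sheaf,
\begin{equation}\label{eq:supp}
    \supp\Psi_pF\subset R_p(\supp F).
\end{equation}
Indeed, let $y\notin R_p(\supp F)$. If $p(y)\notin p(\supp F)$, then
$p^*p_*F$ vanishes at $y$. Otherwise $y$ is the only point of $\supp F$
in its fibre and $p$ is \'etale at $y$. Then $p^*p_*F\to F$ is an
isomorphism on the completed stalks at $y$.

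Put $r=n+2$. Given $(p_1,\dots,p_r)\in\cP^r$, a \textit{chain} from $y_0$
to $y_r$ is a sequence $y_0,\dots,y_r$ with $(y_{k-1},y_k)\in R_{p_k}$
for all $k$.

\begin{lm}\label{lm:chains}
Let $\Gamma\subset X\times X$ be a constructible set of dimension $e$.
The tuples admitting a chain with $(y_0,y_r)\in\Gamma$ form a subset of
codimension at least $\min(n-e,2)$ in $\cP^r$.
\end{lm}

\begin{proof}
Fix $x$ and $y$. For $x\ne y$, the condition $(x,y)\in R_p$ says that a
linear map to $\CC^{n+1}$ has rank at most one on a given plane. It has
codimension $n$ in $\cP$. For $x=y$, it says that the linear map is
degenerate on the affine tangent space of $X$ at $x$, which has
dimension $n+1$. This condition has codimension one.

Consider the sequences $y_0,\dots,y_r$ with ends in $\Gamma$ and with
exactly $j$ indices $k$ such that $y_{k-1}\ne y_k$. For $j\ge1$ they
depend on at most $e+n(j-1)$ parameters, and each imposes a condition of
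codimension at least $nj$ on $\cP^r$. The difference is at least $n-e$.
For $j=0$ they depend on at most $n$ parameters, and each imposes a
condition of codimension $r=n+2$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Let $S=\cM_a\times\cM_b$. Over $S\times\cP^r$ define families $F_0=F$ and
$F_k=\Psi_{p_k}F_{k-1}$, and put $B_k=p_{k*}F_{k-1}$. All of them have
dimension at most $b$. For each fixed tuple, the
sequences~\eqref{eq:residual} give an isomorphism on $S$:
\begin{equation}\label{eq:moved}
    \pair{E}{F}\cong\pair{E}{F_r}^{(-1)^r}\otimes
    \bigotimes_{k=1}^r\pair{E}{p_k^*B_k}^{(-1)^{k-1}}.
\end{equation}
By~\eqref{eq:supp}, the complex defining $\pair{E}{F_r}$ is acyclic at a
point $(s,p_1,\dots,p_r)$ unless there is a chain from $\supp F_s$ to
$\supp E_s$.

In case (1) the set $\supp F_s\times\supp E_s$ has dimension at most
$n-2$. By Lemmas~\ref{lm:chains} and~\ref{lm:hartogs}, the bundle
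$\pair{E}{F_r}$ is trivial on $S\times\cP^r$. Fix any tuple. The other
factors in~\eqref{eq:moved} are trivial by Lemma~\ref{lm:proj}.

In case (2), let $\Omega\subset S\times\cP^r$ be the open set where there
is no chain from $|\pi(F_s)|$ to $|\pi(E_s)|$. By~\eqref{eq:lower}, the
complement of $|\pi(F_s)|\times|\pi(E_s)|$ in
$\supp F_s\times\supp E_s$ has dimension at most $n-2$. The same two
lemmas show that $\pair{E}{F_r}$ is trivial on $\Omega$.

Now take $(\gamma,\delta)\in C_a\times C_b$. The set
$|\delta|\times|\gamma|$ has dimension at most $n-1$. By
Lemma~\ref{lm:chains} we can fix a tuple with no chain from $|\delta|$ to
$|\gamma|$. For each $k$, choose linear subspaces $\Lambda_k$ and
$\Lambda_k'$, of codimensions $a+1$ and $b+1$, which miss respectively
\begin{equation}\label{eq:sets}
    p_k\bigl(|\gamma|\bigr)\qquad\text{and}\qquad
    p_kR_{p_{k-1}}\cdots R_{p_1}\bigl(|\delta|\bigr).
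\end{equation}
Let $U$ be the set of all pairs of cycles for which the chosen tuple and
subspaces have these same properties. It contains $(\gamma,\delta)$. It
is Zariski open, since all the incidence conditions involved are closed
and $X$ is projective.

For the chosen tuple, $S_U$ lies in $\Omega$, so the first factor
in~\eqref{eq:moved} is trivial over $U$. The remaining factors are
trivial over $U$ by Lemma~\ref{lm:proj}, where for $Z_s$ and $Z'_s$ we
take the sets~\eqref{eq:sets} formed from $\pi(E_s)$ and $\pi(F_s)$. The
conditions on dimension hold by~\eqref{eq:lower} and~\eqref{eq:supp}.
\end{proof}

Take $n=3$ and $a=b=1$, and restrict to the diagonal. We obtain

\begin{cor}\label{cor:conj}
On any smooth projective threefold, every $\gamma\in C_1$ has a Zariski
open neighbourhood over which $K$ is trivial. In particular, the
conjecture of Section~\ref{sec:recall} is true.
\end{cor}

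\begin{rem}
The corollary also holds for compactly supported sheaves on a smooth
quasi-projective threefold, because passing to a smooth projective
compactification does not change $\RHom_S(E,E)$.
\end{rem}

\begin{rem}
Of the two factors in~\eqref{eq:halves}, one varies only with $E$ and the
other only with $B$. They play the part of $\Ber V_0$ and $\Ber V_1$. On
a general $X$ the two arguments separate in this way only locally on the
Chow variety. The next section supplies a global substitute.
\end{rem}

\section{Square root on the Chow variety}

Let $X$ now be a Calabi--Yau threefold. We write $\cM=\cM_1$ and
$C=C_1$, and denote by $\cM^m$ the open and closed substack where
$\chi(E)=m$. Every non-zero effective cycle comes from $\cM^m$: take a
sum of line bundles of suitable degrees on its components. The zero
cycle, an isolated point of $C$, comes from $\cM^m$ when $m\ge0$.

It is convenient to enlarge the sheaf of functions slightly. For a
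reduced scheme $Y$, let $\cO^c$ be the structure sheaf of its
seminormalization, which is homeomorphic to $Y$;
see~\cite[I.7.2]{kollar}. Sections of $\cO^c$ are continuous in the
classical topology and can be pulled back by morphisms. The
seminormalization factors through every finite bijective morphism to $Y$
from a reduced scheme. By a \textit{line bundle} on $C^k$ we shall mean
an invertible $\cO^c$-module. The components of $C^k$ are projective, so
\textit{two isomorphisms between line bundles on $C^k$ differ by a
locally constant factor}.

\begin{lm}\label{lm:functions}
Let $\cN=\cM^{m_1}\times\dots\times\cM^{m_k}$, and let $U\subset C^k$ be
a Zariski open subset of its image. Every regular function $g$ on
$\cN_U^{\red}$ is, as a function on points, the pull-back of a unique
element of $\cO^c(U)$.
\end{lm}

\begin{proof}
First we show that the value of $g$ depends only on the cycles. We can
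treat one argument at a time, so let $k=1$. Scaling an extension class
gives a family over the affine line whose non-zero fibres are
isomorphic. Hence $g$ does not change when a sheaf is replaced by the
direct sum of the quotients of a filtration. Nor does it change when a
summand $\cO_x$ is replaced by $\cO_{x_0}$, for a fixed point $x_0$,
since $X$ is projective and connected.

Let $E,E'\in\cM^m$ have the same cycle $\sum d_iD_i$. Both sheaves have
filtrations whose quotients are sheaves $\cO_x$ or non-zero ideal sheaves
on the integral curves $D_i$. Let $I_i$ be the intersection of all the
ideal sheaves on $D_i$ which occur. It has finite colength in each of
them. The two operations above therefore turn each of $E$ and $E'$ into a
sheaf of the form
$\bigoplus I_i^{\oplus d_i}\oplus\cO_{x_0}^{\oplus l}$. The number $l$ is
determined by $m$. Thus $g(E)=g(E')$.

It remains to see that the resulting function on $U$ lies in $\cO^c$. We
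may assume that $U$ is contained in one connected component $Y$ of $C^k$.
The points of $\cN$ are covered by countably many projective schemes,
namely products of Quot schemes. Their images in $Y$ are closed. As $\CC$
is uncountable, finitely many of these images cover $Y$. So there is a
reduced scheme $Q$ mapping to $\cN_U$ such that $Q\to U$ is proper and
surjective. The image of $(\pi,g)\co Q\to U\times\mathbb A^1$ is the graph
of our function. It is closed, and it is proper and bijective over $U$,
hence finite. The seminormalization of $U$ factors through it, which is
the assertion.
\end{proof}

Suppose a line bundle $L$ on $\cN$ is trivial over the members of a
Zariski open cover of $C^k$. By Lemma~\ref{lm:functions}, its transition
functions define a line bundle on the image of $\cN$ in $C^k$. We say
that $L$ \textit{descends} to this bundle. For every family, the
topological line bundle underlying $L$ is its pull-back. Again by the
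lemma, isomorphisms descend. Descent respects tensor products, and it
respects pull-backs by morphisms of stacks which cover morphisms of Chow
varieties.

By Theorem~\ref{thm:local}(2), the bundle $\pair{E}{F}$ on
$\cM^m\times\cM^{m'}$ descends to a line bundle $P_{m,m'}$. By
Theorem~\ref{thm:local}(1), the bundles $\pair{\cO_{x_0}}{F}$ and
$\pair{E}{\cO_{x_0}}$ are trivial. Adding $\cO_{x_0}$ to one of the
sheaves therefore identifies $P_{m,m'}$ with $P_{m+1,m'}$ and with
$P_{m,m'+1}$, wherever the first is defined. So all these bundles are
restrictions of $P:=P_{0,0}$. The symmetry~\eqref{eq:sym} and the
additivity of $\pair{E}{F}$ under direct sums descend too. Their descents
for different values of the Euler characteristics are isomorphisms
between the same line bundles, so they agree up to locally constant
factors. We have proved the following.

\begin{thm}\label{thm:descent}
There is a line bundle $P$ on $C\times C$ to which $\pair{E}{F}$ descends
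on every $\cM^m\times\cM^{m'}$. There are isomorphisms
\begin{equation}\label{eq:biadd}
    P(\delta,\gamma)\cong P(\gamma,\delta),\qquad
    P(\gamma+\gamma',\delta)\cong P(\gamma,\delta)\otimes P(\gamma',\delta)
\end{equation}
on $C^2$ and $C^3$. Up to locally constant factors they induce the
symmetry and the additivity of $\pair{E}{F}$.
\end{thm}

How can one split $P$ into two halves? Since square roots are a
topological matter, it is enough to do so topologically.

Let $Y$ be a connected compact polyhedron, $\Delta\co Y\to Y\times Y$ the
diagonal, and $\sigma$ the exchange of factors. Call a topological
complex line bundle $L$ on $Y\times Y$ \textit{symmetric} if it is given
an isomorphism $\tau\co\sigma^*L\to L$ such that $\tau\circ\sigma^*\tau$
is homotopic to the identity. For any $N$ the bundle $N\otimes\sigma^*N$
has an obvious symmetry. A \textit{half} of $L$ is a line bundle $N$ with
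an isomorphism
\begin{equation*}
    u\co N\otimes\sigma^*N\to L
\end{equation*}
respecting the symmetries up to homotopy. This is our replacement for
$\Ber V_0\otimes\Ber V_1=\Ber V$. On the diagonal the two factors
coincide, so \textit{a half of $L$ defines a square root $\Delta^*N$ of
$\Delta^*L$}.

We use integral cohomology. Since $H^1$ has no torsion, for connected
compact polyhedra $Y$ and $Y'$ we have
\begin{equation*}
    H^2(Y\times Y')=H^2(Y)\oplus H^2(Y')\oplus\bigl(H^1(Y)\otimes H^1(Y')\bigr).
\end{equation*}
We write classes as triples $(e_1,e_2,c)$ and regard the \textit{mixed
part} $c$ as a bilinear form $H_1(Y)\times H_1(Y')\to\ZZ$. For $Y'=Y$,
\begin{equation*}
    \sigma^*(e_1,e_2,c)=(e_2,e_1,-c^T).
\end{equation*}
Thus a symmetric bundle has $c_1(L)=(e,e,\omega)$, with $\omega$
skew-symmetric. If $c$ is the mixed part of $c_1(N)$ for a half $N$, then
$c-c^T=\omega$. The function $\kappa_N(x):=c(x,x)\bmod2$ is then a
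\textit{quadratic refinement} of $\omega$. By this we mean a function
$\kappa\co H_1(Y)/\mathrm{torsion}\to\ZZ/2$ such that
\begin{equation}\label{eq:quadr}
    \kappa(x+y)=\kappa(x)+\kappa(y)+\omega(x,y).
\end{equation}

\begin{lm}\label{lm:half}
Every quadratic refinement of $\omega$ equals $\kappa_N$ for some half
$N$ of $L$. Two halves with the same refinement define isomorphic square
roots of $\Delta^*L$.
\end{lm}

\begin{proof}
Recall that line bundles on $Y\times Y$ are classified by $H^2$, and that
homotopy classes of nowhere vanishing functions form the group
$H^1(Y)\oplus H^1(Y)$.

Let $\kappa$ be given, and choose a basis of $H_1(Y)/\mathrm{torsion}$.
Let $c$ be an upper triangular integer matrix which agrees with $\omega$
above the diagonal and whose diagonal entries lift the values of $\kappa$
on the basis. Then $c-c^T=\omega$ and $c(x,x)\equiv\kappa(x)$. Take $N$
with $c_1(N)=(e,0,c)$. By comparing Chern classes we get an isomorphism
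$u\co N\otimes\sigma^*N\to L$. Under it the two symmetries differ by a
function $f$ such that $f\cdot\sigma^*f$ is null-homotopic. So the class
of $f$ has the form $(\xi,-\xi)$. Multiplying $u$ by a function $g(y_1)$
multiplies $f$ by $g(y_2)/g(y_1)$. If $g$ has class $\xi$, the new $f$ is
null-homotopic, and we have a half.

Let $N$ and $N'$ be halves with the same refinement, and put
$D=N'\otimes N^{-1}$. Then $D\otimes\sigma^*D$ has a trivialization $v$
which is symmetric up to homotopy. We must show that $\Delta^*v$ is the
square of a trivialization of $\Delta^*D$.

We have $c_1(D)=(e_1,-e_1,d)$, where $d$ is symmetric and all the values
$d(x,x)$ are even. Hence $d=d_1+d_1^T$ for an integer form $d_1$. If
$c_1(M)=(e_1,0,d_1)$, then $D\cong M\otimes\sigma^*M^{-1}$. This gives a
symmetric trivialization $v_0$ of $D\otimes\sigma^*D$, and a
trivialization of $\Delta^*D$ with square $\Delta^*v_0$. The function
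$v/v_0$ is symmetric up to homotopy, so its class has the form
$(\xi,\xi)$. Its restriction to the diagonal has class $2\xi$, and
therefore has a continuous square root.
\end{proof}

The existence of a square root here is a topological form of the argument
of~\cite{no}. The dependence on a quadratic refinement is familiar from
theta characteristics; compare~\cite{hs}. It allows us to choose square
roots on all components of $C$ consistently.

\begin{thm}\label{thm:square}
Let $X$ be a smooth projective Calabi--Yau threefold. There is a square
root $q$ of $\Delta^*P$ on $C$ whose pull-back $K^{1/2}=\pi^*q$ is an
orientation of $\cM$ with the following properties.
\begin{enumerate}
\item It is compatible with direct sums: on $\cM\times\cM$ there is an
isomorphism
\begin{equation*}
    K^{1/2}(E\oplus F)\cong K^{1/2}(E)\otimes K^{1/2}(F)\otimes\pair{E}{F}
\end{equation*}
whose square is~\eqref{eq:sum}.
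\item It is Calabi--Yau at every cycle: each $\gamma\in C$ has a
classical neighbourhood over which $K^{1/2}$ is holomorphically trivial,
and a Zariski neighbourhood $U$ such that $K^{1/2}$ is trivial on
$\cM^{\red}_U$.
\end{enumerate}
\end{thm}

\begin{proof}
We begin by choosing the refinements. For connected components $Y,Y'$ of
$C$, addition gives a map $s\co Y\times Y'\to Y''$ into a third
component. Let $H$ be the quotient of $\bigoplus_YH_1(Y)$ by all the
relations
\begin{equation*}
    s_*(x,x')=x+x',\qquad x\in H_1(Y),\quad x'\in H_1(Y'),
\end{equation*}
and then by torsion. The mixed parts of $c_1(P)$ on the products
$Y\times Y'$ define an integer bilinear form $\omega$ on
$\bigoplus_YH_1(Y)$. By~\eqref{eq:biadd} it is skew-symmetric and passes
to $H$. Modulo $2$ it becomes an alternating form on the vector space
$H/2H$. Choose a totally ordered basis $(x_i)$ of this space and put
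\begin{equation*}
    \kappa\Bigl(\sum t_ix_i\Bigr)=\sum_{i<j}t_it_j\,\omega(x_i,x_j).
\end{equation*}
This function satisfies~\eqref{eq:quadr}, and so induces a quadratic
refinement for every component $Y$.

The bundle $P$ on $Y\times Y$ is symmetric, because the square of its
symmetry is a constant. By Lemma~\ref{lm:half} it has a half $N_Y$ with
refinement $\kappa$. Set $q=\Delta^*N_Y$ on $Y$.

Now put $Z=Y\times Y'$, and consider the symmetric bundle
$(s\times s)^*P$ on $Z\times Z$. By~\eqref{eq:biadd},
\begin{equation*}
    P(y_1+y_1',\,y_2+y_2')\cong
    P(y_1,y_2)\otimes P(y_1',y_2')\otimes P(y_1,y_2')\otimes P(y_1',y_2).
\end{equation*}
This isomorphism respects the symmetries up to a constant, since
$Z\times Z$ is connected and projective. The symmetry preserves the first
two factors on the right and exchanges the last two. So the bundle has
two halves:
\begin{equation*}
    (s\times s)^*N_{Y''}\qquad\text{and}\qquad
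    N_Y(y_1,y_2)\otimes N_{Y'}(y_1',y_2')\otimes P(y_1,y_2').
\end{equation*}
At $(x,x')\in H_1(Z)$ their refinements take the values $\kappa(x+x')$
and $\kappa(x)+\kappa(x')+\omega(x,x')$. These are equal
by~\eqref{eq:quadr}. By Lemma~\ref{lm:half} we get an isomorphism of
square roots on $Z$,
\begin{equation*}
    q(y+y')\cong q(y)\otimes q(y')\otimes P(y,y'),
\end{equation*}
which is the second formula in~\eqref{eq:main}.

For every family, $\pi^*q$ is a topological square root of $K$, and it
commutes with base change. As explained in Section~\ref{sec:recall}, it
defines an algebraic square root $K^{1/2}$ on $\cM$, and the last
isomorphism becomes algebraic as well. By Theorem~\ref{thm:descent} its
square is~\eqref{eq:sum} up to a locally constant factor, which we remove
by rescaling. This proves (1).

For (2), let $U$ be a Zariski neighbourhood of $\gamma$ in its connected
component, over which $K$ has a trivializing section. On each $\cM^m_U$
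this section comes from a trivialization of $\Delta^*P$ on $U$. The
square roots of the latter in $q$ form a double covering of $U$, and
$K^{1/2}$ is the line bundle associated with the pull-back of this
covering. It is thus trivial over a contractible neighbourhood of
$\gamma$. By Riemann's existence theorem the covering is algebraic. Hence
on the reduced stack $K^{1/2}$ is the pull-back of an invertible
$\cO_U$-module. There are only finitely many double coverings of $U$, so
after shrinking $U$ these modules are trivial for all $m$ at once.
\end{proof}

\section{Counting curves on threefolds and fourfolds}

We turn to the consequences for enumerative geometry.

Let $X$ be a Calabi--Yau threefold with $H^1(X,\cO_X)=0$, as
in~\cite{mt}, and let $\beta\in H_2(X,\ZZ)$. Let $\Sh_\beta$ be the
projective moduli scheme of stable one-dimensional sheaves of class
$\beta$ with $\chi=1$. It carries a universal family, and
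$\Sh_\beta^{\red}$ maps to the variety $C_\beta$ of cycles of class
$\beta$. Its virtual canonical bundle is the pull-back of $K$, since
$\Ext^0$ and $\Ext^3$ contribute trivial factors. An orientation
determines a self-dual perverse sheaf $\phi$ on it~\cite{bbdjs}.

Suppose that a Calabi--Yau orientation exists near $\gamma$. Maulik and
Toda define integers $n_{g,\gamma}$ in terms of the stalks of the
perverse cohomology sheaves:
\begin{equation*}
    \sum_i\chi\bigl({}^p\mathcal H^i(R\pi_*\phi)_\gamma\bigr)\,y^i=
    \sum_{g\ge0}n_{g,\gamma}\,(y^{1/2}+y^{-1/2})^{2g}.
\end{equation*}
They prove that these integers do not depend on the Calabi--Yau
orientation chosen. Assuming their conjecture, they define $n_{g,\beta}$
as the integral of $n_{g,\gamma}$ over $C_\beta$ with respect to the Euler
characteristic~\cite[\S2]{mt}.

\begin{cor}
The Gopakumar--Vafa invariants $n_{g,\beta}$ of Maulik and Toda are
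defined for all such $X$ and all $\beta$. They are computed by one
perverse sheaf $\phi$ on $\Sh_\beta$, that given by the orientation of
Theorem~\ref{thm:square}:
\begin{equation*}
    \sum_i\chi\bigl(C_\beta,\,{}^p\mathcal H^i(R\pi_*\phi)\bigr)\,y^i=
    \sum_{g\ge0}n_{g,\beta}\,(y^{1/2}+y^{-1/2})^{2g}.
\end{equation*}
\end{cor}

\begin{proof}
By Theorem~\ref{thm:square}(2), this $\phi$ computes $n_{g,\gamma}$ for
every $\gamma$. On a projective variety, the Euler characteristic of a
constructible complex is the integral of the Euler characteristics of its
stalks.
\end{proof}

In the same way, the Calabi--Yau hypothesis on the moduli stack can now
be omitted from the wall-crossing and flop theorems of~\cite{toda}. We
make no claim about the other conjecture of~\cite{mt}, that the
$n_{g,\beta}$ agree with the numbers coming from Gromov--Witten theory.

Curves are also counted by ideal sheaves of subschemes of dimension at
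most one, and by stable pairs. In both cases the moduli scheme is a
disjoint union of projective schemes. The universal object $I$ has class
$[\cO]-[F]$, where $F$ is a family of sheaves of dimension at most one.
As $\pair{\cO}{\cO}$ is trivial,
\begin{equation}\label{eq:pairs}
    \pair{I}{I}\cong\pair{F}{F}\otimes\pair{\cO}{F}^{-1}\otimes\pair{F}{\cO}^{-1}.
\end{equation}
On a threefold the last two factors are equal, by~\eqref{eq:sym}. So the
same bundle $q$ orients these spaces too, by
$\pi^*q\otimes(\Ber R\Gamma_S F)^{-1}$.

What happens when the symplectic form is even? Let $X$ be a Calabi--Yau
fourfold. By~\eqref{eq:sym}, Serre duality now trivializes the square of
$\pair{I}{I}$, for any perfect complex $I$. An \textit{orientation} is a
trivialization of $\pair{I}{I}$ whose square is the given one. It is
needed in order to define the virtual fundamental class. Orientability of
the stack of all perfect complexes was asserted in~\cite{cgj}. Joyce and
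Upmeier~\cite{jub} later corrected the argument, and proved the statement
under an additional condition on $H^3(X,\ZZ)$. For curves no condition is
required.

\begin{thm}\label{thm:four}
On every smooth projective Calabi--Yau fourfold, the stack $\cM_1$, the
Hilbert scheme of subschemes of dimension at most one, and the moduli
scheme of one-dimensional stable pairs are orientable.
\end{thm}

\begin{proof}
On $\cM_1$ the bundle $\pair{E}{E}$ is trivial by
Theorem~\ref{thm:local}(1), with $n=4$ and $a=b=1$. On the other two
spaces $\pair{I}{I}$ is therefore trivial as well, because the last two
factors in~\eqref{eq:pairs} now cancel.

The square of a trivialization differs from the one given by Serre
duality by an invertible function. This function is locally constant on
the reduced space. For the two schemes this follows from projectivity.
For $\cM_1$ it follows from the projectivity of Quot schemes, open subsets
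of which form an atlas. So the function has a square root on the reduced
space. Its square roots are the sections of an \'etale double covering,
and hence extend to the non-reduced space. Dividing the trivialization by
such a square root, we obtain an orientation.
\end{proof}

\end{document}
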